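\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\def\r{{\mathbb R}}
\def\e{{\mathbb E}}
\def\p{{\mathbb P}}
\def\q{{\mathbb Q}}
\def\M{{\mathbb M}}
\def\ee{\mathrm{e}}
\def\LL{{\mathcal L}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1.}}

\begin{document}

\begin{center}
{\Large\bf How small is the maximum of the Riemann zeta function\\[3pt]
on a short interval?}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\leftskip=1.5truecm \rightskip=1.5truecm \small

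\noindent{\slshape\bfseries Summary.} Let $\M_T$ be the maximum of $\log|\zeta|$ on a segment of the critical line of length $2L$, centered at a uniform height in $[T,2T]$. After recentering, $\M_T$ is known to be tight, but only a polynomial upper bound was available for its left tail. We prove unconditionally that
$$\p(\M_T\le \log\log T-y)=\exp\big(-y^{\kappa(L)+o(1)}\big),\qquad \kappa(L)=\frac{\pi}{\arcsin(1/\cosh \pi L)},$$
when $y/\log\log\log T\to\infty$ and $y\le(\log T)^{o(1)}$. In this range the tail is much heavier than the doubly exponential one suggested by random matrices. The proof reduces the question, through a stopping line, to an extremal problem for the small primes.

\medskip
\noindent{\slshape\bfseries Résumé.} Nous déterminons, sans hypothèse de Riemann, l'exposant des déviations inférieures du maximum de $\log|\zeta|$ sur un segment aléatoire de la droite critique. Cet exposant dépend de la longueur du segment et s'exprime par une mesure harmonique.

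}

\section{Introduction}

Let $\tau$ be uniformly distributed on $[T,2T]$. Fix $L>0$ and put
$$\M_T:=\max_{|h|\le L}\log|\zeta(\tfrac12+i\tau+ih)|,\qquad n:=\log\log T .$$
As a function of $h$, $\log|\zeta(\frac12+i\tau+ih)|$ resembles a branching random walk with $n$ generations, the $l$-th of which comes from the primes $p$ with $\ee^{l-1}<\log p\le \ee^l$ (see \cite{ABH}).

Fyodorov, Hiary and Keating \cite{FHK,FK} predicted that $\M_T-n+\frac34\log n$ converges in law. The leading order was obtained by Najnudel \cite{Naj} under the Riemann hypothesis, and unconditionally by Arguin, Belius, Bourgade, Radziwi\l\l\ and Soundararajan \cite{ABBRS}. Harper \cite{Har} proved an upper bound with the correct second term. For $L=1$, Arguin, Bourgade and Radziwi\l\l\ \cite{ABR1,ABR2} then established tightness and showed that the right tail has order $y\ee^{-2y}$. For convergence in law in a different regime (expanding intervals near the critical line), see Ouimet \cite{Oui}.

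Far less is known about the left tail. The limit law put forward in \cite{FHK,FK}, by analogy with random unitary matrices, gives to a deviation below $-y$ the probability
\begin{equation}\label{fhk}
2\ee^{y}K_1(2\ee^{y})=\exp\big(-(2+o(1))\ee^y\big),
\end{equation}
where $K_1$ is the modified Bessel function. A doubly exponential left tail does occur for the planar Gaussian free field (Ding \cite{Ding}). For $\zeta$, the best estimate we know of is that of \cite{ABR2}: for $L=1$ and some $\delta>0$,
\begin{equation}\label{abr}
\p\big(\M_T\le n-\tfrac34\log n-y\big)\le \delta^{-1}y^{-\delta},\qquad 2\le y\le n^{1/10}.
\end{equation}
We know of no previous lower bound. In particular, it was not known how often $|\zeta|$ stays below $(\log T)^\theta$ on a whole interval when $\theta<1$.

The answer involves the exponent
$$\kappa(L):=\frac{\pi}{\arcsin(1/\cosh\pi L)} .$$

\begin{theorem}\label{T:main}
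Let $L>0$ and $0<\varepsilon<1$. There are $c_1,c_2>0$ such that, for all large $T$ and all $y$ with $c_1\log\log\log T\le y\le(\log T)^{c_2}$,
\begin{equation}\label{main}
\exp\big(-y^{\kappa(L)+\varepsilon}\big)\le \p\big(\M_T\le \log\log T-y\big)\le \exp\big(-y^{\kappa(L)-\varepsilon}\big).
\end{equation}
\end{theorem}

The choice $y=(1-\theta)\log\log T$ gives the lower large deviations:

\begin{corollary}
For every $L>0$ and every real $\theta<1$, as $T\to\infty$,
$$\p\Big(\max_{|h|\le L}|\zeta(\tfrac12+i\tau+ih)|\le(\log T)^\theta\Big)=\exp\big(-(\log\log T)^{\kappa(L)+o(1)}\big).$$
\end{corollary}

\begin{remark}\rm
(i) The function $\kappa$ is continuous and increasing, with $\kappa(0+)=2$, $\kappa(1)\approx36.4$ and $\kappa(L)\sim\frac\pi2\ee^{\pi L}$ as $L\to\infty$. The scale $\ee^{\pi L}$ is also visible in Korolev's theorem \cite{Kor} that, under the Riemann hypothesis, $|\zeta|$ exceeds any given constant on every segment of half-length $\frac1\pi\log\log\log T+O(1)$ at height $T$.

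(ii) After enlarging $c_1$, one may center $\M_T$ at $n-\frac34\log n$ in \eqref{main}. So for $c_1\log n\le y\le n^{1/10}$, Theorem \ref{T:main} replaces \eqref{abr} by a two-sided estimate with the exact exponent. It also shows that \eqref{fhk} fails throughout the range of the theorem, whatever $L$ is.

(iii) We do not treat $y=O(\log n)$, because our estimates locate the maximum only up to an error of that size. In particular we prove nothing about the tail of the conjectured limit law itself.
\end{remark}

The method comes from Hu's study \cite{Hu} of the minimum of a branching random walk. There the tree is cut along a stopping line $\LL$. Each particle of $\LL$ has its own chance to produce an extreme descendant, so the probability that none does is essentially $\e[\ee^{-c\#\LL}]$. This Laplace transform is then read off from the small deviations of a cascade. It is doubly exponentially small if the line cannot be thinned (the B\"ottcher case), and much larger if it can (the Schr\"oder case).

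For $\zeta$, we take as $\LL$ the points of a grid at which the small primes have not pushed the field below $-y/3$, and we bound the left tail by a Laplace transform of $\#\LL$ (Proposition \ref{P:line}). It turns out that $\zeta$ is on the Schr\"oder side, since the small primes can empty the line altogether. The price is more than Gaussian because a prime $p$ can contribute only $p^{-1/2}$. The next result computes this price, and takes the place of the small deviations of the cascade. We write $\widehat\varphi(\xi):=\int\ee^{-i\xi h}\varphi(dh)$ for a measure or a density $\varphi$.

\begin{theorem}\label{T:primes}
Let $L>0$, $0<\varepsilon<1$ and $\kappa=\kappa(L)$. There is $c_3>0$ such that the following holds for all large $y$.
\begin{description}
\item[(i)] There is a probability density $\varphi$ on $[-L,L]$, bounded by $y$, such that
\begin{equation}\label{dual}
\sum_{p\le y^{\kappa-\varepsilon}}\frac{|\widehat\varphi(\log p)|}{\sqrt p}\le\frac y{10},\qquad
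\sum_{p> y^{\kappa-\varepsilon}}\frac{|\widehat\varphi(\log p)|^2}{p}\le y^{2-\kappa+\varepsilon}.
\end{equation}
\item[(ii)] There are complex numbers $(a_p,\ p\le y^{c_3})$ such that $|a_p|\le\frac14$ and
\begin{equation}\label{primal}
\sum_p|a_p|^2\le y^{\kappa+\varepsilon},\qquad \max_{|h|\le L}\ \re\sum_p a_p\,p^{-1/2-ih}\le-y .
\end{equation}
\end{description}
\end{theorem}

Part (ii) gives the lower bound in \eqref{main} through the resonance method of Soundararajan \cite{Sou}. Part (i) controls $\#\LL$. Beyond the line we use Bramson's truncated second moment \cite{Bra}, which was adapted to $\zeta$ in \cite{ABH,ABBRS,ABR2}, and Kahane's Gaussian interpolation \cite{Kah}.

Section \ref{S:2} gathers what we need about primes, about $\zeta$ and about one harmonic function. Theorem \ref{T:primes} is proved in Section \ref{S:3}, and Theorem \ref{T:main} in Section \ref{S:4}.

The letter $p$ always denotes a prime. The positive constants $c,C$, and those implied by $O(\cdot)$, may change from line to line. They may depend on $L$, $\varepsilon$ and other parameters fixed in terms of these, but never on $T$ or $y$. Inequalities are asserted for $T$ and $y$ large enough.

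\section{Preliminaries}\label{S:2}

\subsection{Estimates on sums over primes}

We use the estimates of Chebyshev and Mertens without comment. The prime number theorem with its classical error term gives, for large $t$ and $t^{-2}\le\delta\le1$,
\begin{equation}\label{pnt1}
\#\{p:\ t<\log p\le t+\delta\}\ge \delta\ee^t/(2t).
\end{equation}
It also gives $\sum_{\alpha<\log p\le\beta}p^{-1-iu}=\int_\alpha^\beta\ee^{-iu\xi}\,d\xi/\xi+O(\ee^{-c\sqrt\alpha})$ for $1\le\alpha<\beta$ and $0<|u|\le2L$. Integration by parts and Abel summation then show that, for any nonincreasing $\varpi$ with values in $[0,1]$,
\begin{equation}\label{pnt2}
\Big|\sum_{\alpha<\log p\le\beta}\varpi(\log p)\,p^{-1-iu}\Big|\le\frac{C}{|u|\alpha}.
\end{equation}
For distinct positive integers $d,d'$, direct integration gives
\begin{equation}\label{mv}
\big|\e[(d/d')^{i\tau}]\big|\le 2\max(d,d')/T .
\end{equation}

Let $(Z_p)$ be independent and uniform on the unit circle. Let $Y=\re\sum b_pZ_p$ be a finite sum and $\sigma^2=\sum|b_p|^2$. The power series $\e[\ee^{tY}]=\prod_p\sum_{j\ge0}(t^2|b_p|^2/4)^j/(j!)^2$ is dominated, coefficient by coefficient, by $\exp(t^2\sigma^2/4)$. Hence, for $t\ge0$ and integers $j\ge1$,
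\begin{equation}\label{hoef}
\p(Y\ge t)=\p(Y\le -t)\le\ee^{-t^2/\sigma^2},\qquad \frac{\e[Y^{2j}]}{(2j)!}\le\frac{(\sigma^2/4)^j}{j!}.
\end{equation}

\subsection{Estimates on the zeta function}

Besides the convexity bound, the bound $\int_0^T|\zeta(\frac12+it)|^2dt=O(T\log T)$ and the count of the zeros $\beta+i\gamma$ (see \cite{Tit}), we need three known results.

\begin{fact}\label{F}
{\rm (a) (Selberg \cite{Sel}; \cite{Tit}, Theorem 9.19(C))} Uniformly in $\sigma\ge\frac12$, the number of zeros with $\beta>\sigma$ and $|\gamma|\le T$ is $O(T^{1-(\sigma-1/2)/4}\log T)$.

{\rm (b) (Selberg \cite{Sel}; Tsang \cite{Tsa}, Lemma 5)} Let $K$ be entire, and suppose that $V(u):=\max_{0\le\alpha\le3/2}|K(u-i\alpha)|$ is $O(u^{-2})$ as $|u|\to\infty$. Then for $t\ge1$, with an absolute implied constant,
\begin{align*}
\int_\r\log\zeta(\tfrac12+it+iu)K(u)\,du={}&\sum_p\sum_{j\ge1}\frac{\widehat K(j\log p)}{j\,p^{j(1/2+it)}}\\
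&+2\pi\sum_{\beta>1/2}\int_0^{\beta-1/2}K(\gamma-t-i\alpha)\,d\alpha+O(V(-t)).
\end{align*}

{\rm (c) (a weak form of \cite{BCR}, Theorem 1; see also \cite{BCH})} Let $\phi$ be smooth and supported in $[1,2]$, and let $A(s)=\sum_{d\le T^{1/10}}\alpha_d\,d^{-s}$ with $|\alpha_d|\le1$. Then
$$\int|\zeta A(\tfrac12+it)|^2\phi(\tfrac tT)\,dt=\sum_{d,d'}\frac{\alpha_d\overline{\alpha_{d'}}}{[d,d']}\int\Big(\log\frac{t\,(d,d')^2}{2\pi dd'}+2\gamma_0\Big)\phi(\tfrac tT)\,dt+O(T^{3/4}).$$
Here $\gamma_0$ is Euler's constant, and the implied constant depends only on bounds for $\phi$ and its derivatives.
\end{fact}

The next two lemmas bound $\M_T$ from above and from below. Both have to be strictly local, because on the events of interest $\zeta$ may be very large just outside the interval.

\begin{lemma}\label{L:up}
Fix $0<\eta\le\frac14$. Then
$$\ee^{2\M_T}\le C\log T\,\Big(\int_{|h|\le L+\eta}|\zeta(\tfrac12+i\tau+ih)|^2dh+T^{-2}\Big).$$
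\end{lemma}

\pf{Lemma \ref{L:up}} Let $|t-\tau|\le L$. The function $v\mapsto\zeta(\frac12+it+iv)$ is analytic and bounded by $T$ on $|v|\le\frac12$. Its Taylor polynomial $P$ of degree $d=\lceil3\log T\rceil$ therefore approximates it within $T^{-1}$ on $[-\eta,\eta]$. The Legendre polynomials satisfy $(j+\frac12)P_j(0)^2\le1$. Expanding $P$ in that basis, we get $|P(0)|^2\le\frac{d+1}\eta\int_{-\eta}^\eta|P|^2$. Since $P(0)=\zeta(\frac12+it)$, the Lemma follows. $\Box$

\medskip
Put $k(u):=(1-|u|)^+\ee^{-|u|}$.

\begin{lemma}\label{L:low}
Fix $0<\eta<L$. Let $n^2\le Q\le(\log T)^{1/3}$ and $B:=(\log T)/Q$. Outside an event of probability at most $\ee^{-Q/5}$, we have for all $|h|\le L-\eta$,
$$S(h):=\re\sum_p\sum_{j\ge1}\frac{k(j\log p/B)}{j\,p^{j(1/2+i\tau+ih)}}\le\max(\M_T,-Q)+4 .$$
\end{lemma}

\pf{Lemma \ref{L:low}} Let $K(z):=\frac1{2\pi}\int k(\xi/B)\ee^{i\xi z}d\xi$. Two integrations by parts give
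\begin{equation}\label{Kb}
|K(u-i\alpha)|\le \frac{CB\,\ee^{2B\alpha}}{1+B^2u^2},\qquad u\in\r,\ \alpha\ge0 .
\end{equation}
The function $u\mapsto\re K(u-i\alpha)$ has Fourier transform
$$(1-|\xi|/B)^+\cdot\tfrac12\big(\ee^{-(1/B-\alpha)|\xi|}+\ee^{-(1/B+\alpha)|\xi|}\big).$$
For $0\le\alpha\le1/B$ this is a characteristic function, so $\re K(u-i\alpha)\ge0$. In particular $K$ is a probability density on $\r$.

Take real parts in Fact \ref{F}(b) with $t=\tau+h$, and discard the nonnegative contribution of $\alpha\le1/B$. By \eqref{Kb},
\begin{equation}\label{Sh}
S(h)\le\int K(u)\log|\zeta(\tfrac12+i\tau+ih+iu)|\,du+C\Sigma+1,\quad
\Sigma:=B\sum_{\beta>\frac12+\frac1B}\frac{\ee^{2B(\beta-1/2)}}{1+(\gamma-\tau)^2}.
\end{equation}
The zeros with $|\gamma|>3T$ contribute $O(T^{-1/2})$ to $\Sigma$. We group the others according to $j<B(\beta-\frac12)\le j+1$. Fact \ref{F}(a) gives
$$\e[\Sigma]\le CB\log T\sum_{j\ge1}\ee^{2j-jQ/4}+CT^{-1/2}\le C(\log T)^2\ee^{-Q/4}.$$

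The part $|u|\le\eta$ of the integral in \eqref{Sh} has $K$-mass $1-O(1/B)$, so it is at most $\max(\M_T,-Q)+1$. For $|u|>\eta$ we have $K(u)\le CB^{-1}(1+(h+u)^2)^{-1}$. By Jensen's inequality the remaining part is thus at most $CB^{-1}\log(1+\Sigma')$, where
$$\Sigma':=\int_\r|\zeta(\tfrac12+i\tau+iv)|^2\frac{dv}{\pi(1+v^2)}.$$
The second moment bound for $|v|\le T$ and the convexity bound for $|v|>T$ give $\e[\Sigma']\le C\log T$. By Markov's inequality and $Q\ge n^2$, we have $C\Sigma\le1$ and $\Sigma'\le\ee^Q$ outside an event of probability at most $\ee^{-Q/5}$. As $Q/B\to0$, this proves the Lemma. $\Box$

\subsection{A harmonic measure}

For $\ell>0$, let $D_\ell:=\{|\re w|<\frac12\}\setminus\{ih:|h|\ge\ell\}$ and
$$\Omega_\ell(w):=\frac2\pi\arcsin\Big(\frac{\cos\pi w}{\cosh\pi\ell}\Big),\qquad w\in D_\ell .$$
Since $\cos\pi(a+ih)=\cos\pi a\cosh\pi h-i\sin\pi a\sinh\pi h$, the argument of $\arcsin$ stays in $\{\re z>0\}\setminus[1,\infty)$. Thus $\Omega_\ell$ is analytic in $D_\ell$, and $0<\re\Omega_\ell<1$. In fact $\re\Omega_\ell$ is the harmonic measure of the two slits.

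The restriction of $\Omega_\ell$ to $0<\re w<\frac12$ extends continuously to the closed strip, and boundary values will always refer to this extension. From the formula we read that
\begin{equation}\label{Om}
\begin{aligned}
&\re\Omega_\ell(\tfrac12+ih)=0\quad(h\in\r),\qquad \re\Omega_\ell(ih)=1\quad(|h|\ge\ell),\\
&\Omega_\ell(ih)\ \mbox{is real and}\ \ \Omega_\ell(ih)\ge\Omega_\ell(0)=2/\kappa(\ell)\quad(|h|\le\ell).
\end{aligned}
\end{equation}

\section{Proof of Theorem \ref{T:primes}}\label{S:3}

Both parts use the functions $\exp(w^2\pm s\Omega_\ell(w))$, with opposite signs.

\subsection{Proof of Theorem \ref{T:primes}: the averaging density}

Let $\omega:=2/\kappa$ and define $s$ by $\ee^{2s}=y^{\kappa-\varepsilon}$, so that $\ee^{s\omega}=y^{1-\varepsilon/\kappa}$. Put $F(w):=\exp(w^2-s\Omega_L(w))$. By \eqref{Om}, $0<F(ih)\le\ee^{-s\omega}$ for $|h|\le L$. As $\Omega_L$ is Lipschitz near $0$, we have $\int_{-L}^LF(ih)dh\ge c\,\ee^{-s\omega}/s$. Let $\varphi$ be the probability density on $[-L,L]$ proportional to $F(ih)$. Then $\varphi\le Cs\le y$.

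By Cauchy's theorem, $F(w)\ee^{-\xi w}$ has the same integral on the lines $\re w=0$ and $\re w=\frac12$. On the second line, $|F(\frac12+ih)|=\ee^{1/4-h^2}$. Consequently
$$|\widehat\varphi(\xi)|\le Cs\,\ee^{s\omega}\big(\ee^{-\xi/2}+\ee^{-s}|b(\xi)|\big),\qquad b(\xi):=\int_{|h|>L}\ee^sF(ih)\ee^{-i\xi h}dh .$$
The integrand defining $b$ has modulus $\ee^{-h^2}$. Hence $|b|\le C$, and by Plancherel's formula
$$\sum_p\frac{|b(\log p)|^2}p\le C\sum_{j\ge0}\max_{[j,j+1]}|b|^2\le C\big(\|b\|_2^2+\|b'\|_2^2\big)\le C .$$
It follows that the first sum in \eqref{dual} is at most $Cs^2\ee^{s\omega}=o(y)$. The second is at most $Cs^2\ee^{2s\omega-2s}=o(y^{2-\kappa+\varepsilon})$. $\Box$

\subsection{Proof of Theorem \ref{T:primes}: the coefficients}

Choose $\eta\in(0,\frac14)$ and $\delta>0$ so small that, with $\ell:=L+2\eta$ and $\omega:=2/\kappa(\ell)$, we have $2\delta<\omega$ and $2/(\omega-2\delta)<\kappa+\varepsilon$. Define $s$ by $\ee^{(\omega-2\delta)s}=y$. Put
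$$F(w):=\exp(w^2+s\Omega_\ell(w)),\qquad A(\xi):=\frac1{2\pi}\int_\r F(ih)\ee^{i\xi h}dh .$$
By \eqref{Om}, $F(ih)$ is real and at least $c\,\ee^{s\omega}$ for $|h|\le L$. Integrating $F(w)\ee^{\xi w}$ on $\re w=0$ or on $\re w=\frac12$, we find
\begin{equation}\label{Ab}
|A(\xi)|\le\min(\ee^s,\ee^{\xi/2}),\qquad\xi\in\r .
\end{equation}
We first remove the extreme frequencies of $F$, and then move the others onto the points $\log p$.

\medskip
{\it Step 1: truncation.} Let $\xi_0:=2s/\eta$. Let $\chi$ be the convolution of $1_{[-\xi_0,\xi_0]}$ with the centered Gaussian density of variance $2s/\eta^2$. For $|h|\le L$,
\begin{equation}\label{sinc}
\int_\r A(\xi)\chi(\xi)\ee^{-i\xi h}d\xi=\int_\r f(u)\frac{\sin\xi_0u}{\pi u}\,du,\qquad f(u):=F(i(h+u))\,\ee^{-su^2/\eta^2}.
\end{equation}
The region $|u|>\eta$ contributes $O(1)$, because $|F(iv)|\le\ee^{s-v^2}$.

The function $f$ is analytic on the disc $|u|\le\eta$, since there $i(h+u)\in D_\ell$. Write the sine as a difference of exponentials. Move the integral over $[-\eta,\eta]$ to the upper half-circle for $\ee^{i\xi_0u}$, and to the lower one for $\ee^{-i\xi_0u}$. The pole at $0$ gives $f(0)=F(ih)$. At a point $u=\eta\ee^{i\vartheta}$ of the relevant half-circle,
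$$|f(u)\ee^{\pm i\xi_0u}|\le2\exp\big(s-s\cos2\vartheta-2s|\sin\vartheta|\big)\le2 .$$
So \eqref{sinc} equals $F(ih)+O(1)$.

For $\xi\ge\xi_0$ we have $\chi(\xi)\le\exp(-\eta^2(\xi-\xi_0)^2/4s)$, whence $\int_{2\xi_0}^\infty\chi\le C\ee^{-s}$. Together with \eqref{Ab}, this gives
\begin{equation}\label{trunc}
F(ih)=\int_{\delta s}^{2\xi_0}A(\xi)\chi(\xi)\ee^{-i\xi h}d\xi+O(\ee^{\delta s}),\qquad|h|\le L .
\end{equation}

{\it Step 2: interpolation at primes.} Let $q:=\lceil s/\sqrt{\log s}\,\rceil$ and $\xi\in[\delta s,2\xi_0]$. By \eqref{pnt1}, each of the intervals $(\xi+\frac{2j-1}{2q},\xi+\frac{2j}{2q}]$, $1\le j\le q$, contains at least $\ee^\xi/s^3$ numbers $\log p$. Pick one such number $x_j$ in each interval. Then $|x_j-x_{j'}|\ge|j-j'|/(2q)$.

The Lagrange basis polynomials for these nodes are therefore bounded at $\xi$ by
$$\frac{(2q)^{q-1}}{(j-1)!\,(q-j)!}\le C^q=\ee^{o(s)}.$$
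For $|h|\le L$, the error in interpolating $x\mapsto\ee^{-ixh}$ at $\xi$ is at most $2L^q/q!\le\ee^{-2s}$. Averaging over all choices of the nodes, we obtain numbers $\pi_p(\xi)$, which do not depend on $h$ and vanish unless $\xi\le\log p\le\xi+1$, such that
$$|\pi_p(\xi)|\le\ee^{o(s)}/p,\qquad \Big|\ee^{-i\xi h}-\sum_p\pi_p(\xi)p^{-ih}\Big|\le\ee^{-2s}\quad(|h|\le L).$$

Now define
$$a_p:=-\ee^{-\delta s}\sqrt p\int_{\delta s}^{2\xi_0}A(\xi)\chi(\xi)\pi_p(\xi)\,d\xi .$$
These numbers vanish for $p>\ee^{2\xi_0+1}$, which is at most a fixed power of $y$. By \eqref{Ab}, $|a_p|\le\frac14\min(1,\ee^s/\sqrt p)$. Hence $\sum|a_p|^2\le C\ee^{2s}\le y^{\kappa+\varepsilon}$. Finally, by \eqref{trunc}, for $|h|\le L$,
$$\re\sum_pa_pp^{-1/2-ih}=-\ee^{-\delta s}F(ih)+O(1)\le-c\,\ee^{(\omega-\delta)s}+O(1)\le-y .\qquad\Box$$

\section{Proof of Theorem \ref{T:main}}\label{S:4}

Throughout this section, $\kappa:=\kappa(L)>2$.

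\subsection{The lower bound in \eqref{main}}

Choose $\eta\in(0,\frac14]$ with $\kappa(L+\eta)\le\kappa+\varepsilon/4$. Apply Theorem \ref{T:primes}(ii) with $L+\eta$, $\varepsilon/4$ and $2y$ in place of $L$, $\varepsilon$ and $y$. If $c_2$ is small, the primes involved are at most $\sqrt{\log T}$, so their product $N$ is $T^{o(1)}$. We may also assume $c_2\le\frac12$.

Choose $r_p$ with $\overline{r_p}/(1+|r_p|^2)=a_p$ and $|r_p|\le2|a_p|\le\frac12$. Fix a smooth $\phi\not\equiv0$ with values in $[0,1]$ and support in $[1.1,1.9]$. Put
$$R(t):=\prod_p(1+r_pp^{-it})=\sum_{d|N}r_d\,d^{-it},\qquad \mathcal W:=|R(\tau)|^2\phi(\tau/T),\qquad\Pi:=\prod_p(1+|r_p|^2).$$
Off-diagonal terms are negligible, by \eqref{mv} and its analogue with the weight $\phi$. Thus
\begin{equation}\label{W}
\e[\mathcal W]\ge c\,\Pi\ge c,\qquad \e[\mathcal W^2]\le1+\prod_p(1+4|r_p|^2+|r_p|^4)\le2\exp\big(Cy^{\kappa+\varepsilon/2}\big).
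\end{equation}

Let $|h|\le L+\eta$. After the change of variable $t=\tau+h$, we apply Fact \ref{F}(c) with $\alpha_d=r_d\,d^{1/2+ih}/\sqrt N$. The main term is expressed through
$$E(z):=N\sum_{d,d'}\frac{\alpha_d\overline{\alpha_{d'}}}{[d,d']}\Big(\frac{(d,d')^2}{dd'}\Big)^{z}=\prod_p\Big(1+|r_p|^2+2\re(\overline{r_p}\,p^{-ih})\,p^{-1/2-z}\Big),$$
and we get
$$\e\big[\mathcal W\,|\zeta(\tfrac12+i\tau+ih)|^2\big]\le C\big(E(0)\log T+|E'(0)|\big)+T^{-1/5}.$$
At $z=0$ every factor of the product is at least $\frac14$, so $|E'(0)|\le CE(0)\log T$. Moreover, by \eqref{primal},
$$E(0)=\Pi\prod_p\big(1+2\re(a_pp^{-1/2-ih})\big)\le\Pi\,\ee^{-4y}.$$
Since $T^{-1/5}\le\ee^{-4y}$, Lemma \ref{L:up} now yields $\e[\mathcal W\ee^{2\M_T}]\le C\ee^{2n-4y}\,\e[\mathcal W]$. By Markov's inequality, $\e[\mathcal W1_{(\M_T\le n-y)}]\ge\frac12\e[\mathcal W]$. The Cauchy--Schwarz inequality and \eqref{W} give
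$$\p(\M_T\le n-y)\ge\frac{\e[\mathcal W]^2}{4\,\e[\mathcal W^2]}\ge\exp(-y^{\kappa+\varepsilon}).\qquad\Box$$

\subsection{The upper bound in \eqref{main}}

Fix $\ell<L$ with $\kappa(\ell)\ge\kappa-\varepsilon/4$, and take $c_2\le1/(300\kappa)$. Our parameters are
$$x:=n+y,\qquad J:=\lceil x^{10\kappa}\rceil,\qquad Q:=J^8,\qquad B:=\frac{\log T}Q,\qquad m:=\lceil\log(B/J^4)\rceil .$$
Then $n^2\le Q\le(\log T)^{1/3}$, $m=n-12\log J+O(1)$ and $n/2\le m\le n$. For integers $|j|\le\ell J+1$, define
$$H_j:=\Big\{\frac jJ+\frac{d}{J^4\ee^{m}}:\ d=0,1,\dots,\lfloor\ee^m\rfloor-1\Big\},\qquad H:=\bigcup_jH_j .$$
We have $\#H\le\ee^n$. Points of $H_j$ and $H_{j'}$ are at distance at least $|j-j'|/(2J)$.

Given complex numbers $(Z_p)$, put $k_p:=k(\log p/B)$ and, for $0\le l\le m$,
$$U(h):=\re\sum_{\log p\le J^4}\frac{k_pZ_p}{p^{1/2+ih}},\qquad W_l(h):=\re\sum_{J^4<\log p\le J^4\ee^l}\frac{k_pZ_p}{p^{1/2+ih}} .$$
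Under $\p$ we take $Z_p=p^{-i\tau}$. Under an auxiliary probability $\q$ the $Z_p$ are independent. They are uniform on the unit circle if $\log p\le J^4$, and standard complex Gaussian otherwise. We write $\q[\,\cdot\,]$ for the expectation. The $\q$-variance of $W_l(h)$ is
$$v_l:=\frac12\sum_{J^4<\log p\le J^4\ee^l}\frac{k_p^2}p=\frac l2+O(1),$$
because $k_p=1-O(\log p/B)$. Put $X_l(h):=W_l(h)-2v_l$.

The role of the stopping line is played by
$$\LL:=\{h\in H:\ -y/3\le U(h)\le x^\kappa\}.$$
The upper bound in \eqref{main} follows at once from the next two statements.

\begin{proposition}\label{P:line}
If $c_1$ is large enough, then
$$\p(\M_T\le n-y)\le4\,\q\big[\exp(-m^{-5}\ee^{-m}\#\LL)\big]+3\ee^{-J}.$$
\end{proposition}

\begin{lemma}\label{L:size}
We have $\q\big[\exp(-m^{-5}\ee^{-m}\#\LL)\big]\le\exp(-y^{\kappa-2\varepsilon/3})$.
\end{lemma}

\pf{Lemma \ref{L:size}} Let $\varphi$ be given by Theorem \ref{T:primes}(i) for $\ell$ and $\varepsilon/4$, and let $Y:=y^{\kappa(\ell)-\varepsilon/4}$. Define a probability $\mu$ on $H$ by spreading the $\varphi$-mass of $[\frac jJ,\frac{j+1}J)$ uniformly over $H_j$. Then $\mu(H_j)\le y/J$, and $|\widehat\mu(\xi)-\widehat\varphi(\xi)|\le\xi/J$ for $\xi\ge0$. Consider
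$$\overline U:=\sum_{h\in H}\mu(h)U(h)=\re\sum_{\log p\le J^4}\frac{k_p\,\widehat\mu(\log p)}{\sqrt p}Z_p .$$
By \eqref{dual}, the primes $p\le Y$ contribute at most $y/10+C\sqrt Y/J\le y/8$ in absolute value. Also
$$\sum_{\log Y<\log p\le\sqrt J}\frac{|\widehat\mu(\log p)|^2}p\le2y^{2-\kappa+\varepsilon/2}+\frac CJ .$$
For the remaining primes we expand $|\widehat\mu|^2$ as a sum over pairs of points. We use Mertens' estimate for pairs in the same $H_j$, and \eqref{pnt2} for the other pairs. This gives
$$\sum_{\sqrt J<\log p\le J^4}\frac{|\widehat\mu(\log p)|^2}p\le\frac{Cy}J\Big(\log J+\sum_{1\le j\le CJ}\frac{\sqrt J}j\Big)\le y^{2-\kappa}.$$
Hence, by \eqref{hoef}, $\q(\overline U<-y/4)\le\exp(-cy^{\kappa-\varepsilon/2})$. By \eqref{hoef} again,
$$\q\big(\max_HU>x^\kappa\big)\le\ee^n\exp(-x^{2\kappa-1})\le\exp(-x^\kappa).$$

Outside these two events, $-\frac y4\le-\frac y3(1-\mu(\LL))+x^\kappa\mu(\LL)$, so $\mu(\LL)\ge y/(24x^\kappa)$. Each point has $\mu$-mass at most $y/(J\lfloor\ee^m\rfloor)$. Therefore $m^{-5}\ee^{-m}\#\LL\ge cJx^{-\kappa-5}\ge x^\kappa$, which proves the Lemma. $\Box$

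\medskip
To prove Proposition \ref{P:line} we majorize the indicator of $\{\M_T\le n-y\}$, outside a negligible event, by a smooth function of $(Z_p)$. Let $\lambda:=2m$. For a bounded interval $I$, let $g_I$ be the convolution of $1_I$ with the probability density $\lambda/(\pi\cosh\lambda u)$. Then
\begin{equation}\label{g}
0<g_I(u)\le\ee^{-\lambda\,{\rm dist}(u,I)},\qquad g_I(u)\ge1-2\ee^{-\lambda\,{\rm dist}(u,I^c)},\qquad|g_I'|\le\lambda g_I .
\end{equation}
Moreover $|\widehat{g_I}(\xi)|\le|I|/\cosh(\pi\xi/2\lambda)$. Define
$$\psi(h):=g_{[-y/3-1,\,x^\kappa+1]}(U(h)),\qquad G(h):=g_{[-2,1]}(X_m(h))\prod_{l=1}^mg_{[-m-1,2]}(X_l(h)),$$
$$N_j:=m^{-3}\sum_{h\in H_j}\psi(h)G(h),\qquad F_j:=1-N_j+\tfrac12N_j^2,\qquad\Phi:=\prod_jF_j .$$
Thus $N_j$ is a smoothed count of the extreme points of $H_j$ that descend from $\LL$. Note that $F_j\ge\frac16(1+N_j^2)$, and that $\psi\ge\frac12$ on $\LL$.

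\begin{lemma}\label{L:mom}
For $h\in H_j$, we have
$$\q[G(h)]\ge c\,m^{-3/2}\ee^{-m},\qquad \sum_{h'\in H_j}\q[G(h)G(h')]\le Cm\,\ee^{-m}.$$
\end{lemma}

\pf{Lemma \ref{L:mom}} Under the probability $\ee^{2X_m(h)+2v_m}\cdot\q$, the sequence $(X_l(h))_{l\le m}$ has the law of a standard Brownian motion at the times $v_l$. By the reflection principle, this motion stays below $1$ up to time $v_m$ and ends in $[-1,0]$ with probability at least $cm^{-3/2}$. It goes below $-m$ before $v_m$ with probability at most $\ee^{-cm}$. If the first event occurs and the second does not, then $G(h)\ge\frac12$ by \eqref{g}, and $\ee^{-2X_m(h)}\ge1$. As $2v_m=m+O(1)$, the first estimate follows.

By \eqref{g}, $G(h)\le C\ee^{2X_m(h)-2X_l(h)}$ for every $0\le l\le m$, where $X_0=0$. In particular $\q[G(h)^2]\le\q[G(h)]\le C\ee^{-m}$.

Let $|h-h'|=d/(J^4\ee^m)$ with $d\ge1$, and take $l:=\lfloor m-\log d\rfloor$. By \eqref{pnt2}, the covariance of $W_m(h)$ and $W_m(h')-W_l(h')$ is $O(1)$. Hence
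$$\q[G(h)G(h')]\le C\,\q\big[\ee^{2X_m(h)+2X_m(h')-2X_l(h')}\big]\le C\ee^{-2v_m-2(v_m-v_l)}\le C\ee^{-m}/d .$$
It remains to sum over $d$. $\Box$

\begin{lemma}\label{L:dec}
We have $\q[\Phi]\le2\,\q\big[\exp(-m^{-5}\ee^{-m}\#\LL)\big]$.
\end{lemma}

\pf{Lemma \ref{L:dec}} We argue conditionally on $(Z_p,\ \log p\le J^4)$, so that $\psi$ and $\LL$ are fixed. By Lemma \ref{L:mom} and $\psi\le1$,
$$\q[N_j]\ge c\,m^{-9/2}\ee^{-m}\sum_{h\in H_j}\psi(h),\qquad \q[N_j^2]\le Cm^{-5}\ee^{-m}\sum_{h\in H_j}\psi(h)\le\q[N_j].$$
Therefore
\begin{equation}\label{Fj}
\q[F_j]\le1-\tfrac12\q[N_j]\le\exp\big(-m^{-5}\ee^{-m}\#(\LL\cap H_j)\big).
\end{equation}

We now show that the $F_j$ are almost independent. View $\Phi$ as a smooth function of the Gaussian vector $X=(X_l(h))_{1\le l\le m,\,h\in H}$, which is divided into blocks indexed by $j$. Let $X'$ be independent of $X$, with independent blocks having the same laws as those of $X$. Let $\bar X$ be the common mean, and put
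$$f(t):=\q\big[\Phi\big(\bar X+\sqrt t\,(X-\bar X)+\sqrt{1-t}\,(X'-\bar X)\big)\big],\qquad0\le t\le1 .$$
Gaussian integration by parts gives $f'(t)=\frac12\sum_{a,b}{\rm Cov}(X_a,X_b)\,\q[\partial_a\partial_b\Phi]$. Here the sum runs over the pairs of coordinates lying in different blocks, and the derivatives are taken at the interpolated vector.

By \eqref{pnt2}, these covariances are $O(J^{-3})$. By \eqref{g}, $\sum_a|\partial_aN_j|\le(m+1)\lambda N_j$, so
$$\sum_a|\partial_aF_j|\le(m+1)\lambda N_j|N_j-1|\le Cm^2F_j .$$
There are $O(J^2)$ pairs of blocks. It follows that $|f'(t)|\le Cm^4J^{-1}f(t)$, and so $f(1)\le2f(0)=2\prod_j\q[F_j]$. We conclude by \eqref{Fj}. $\Box$

\begin{lemma}\label{L:tr}
We have $|\e[\Phi]-\q[\Phi]|\le\ee^{-J}$.
\end{lemma}

\pf{Lemma \ref{L:tr}} For $b=(b_p,\ \log p\le B)$, put $Y_b:=\re\sum b_pZ_p$ and $r(b):=\max_p\sqrt p\,|b_p|$. Consider functions of the form $\int\ee^{iY_b}\nu(db)$, where $\nu$ is a complex measure, and call $\int\ee^{r(b)/\lambda}|\nu|(db)$ the size of such a representation. The size is subadditive under sums. It is submultiplicative under products, because $r(b+b')\le r(b)+r(b')$.

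By Fourier inversion, each factor $g_I(\cdot)$ in $\psi(h)G(h)$ has size at most $C|I|\lambda\le x^{\kappa+2}$. So each $F_j$ has size at most $\exp(Cx^2)$, and $\Phi$ has a representation $\nu$ of size at most $\exp(CJx^2)\le\ee^{J^2}$. In particular $|\nu|(r(b)>J^3)\le\ee^{-J^2}$. It is thus enough to show that
\begin{equation}\label{cf}
\big|\e[\ee^{iY_b}]-\q[\ee^{iY_b}]\big|\le CJ^{12}\ee^{-J^4}\qquad\mbox{whenever } r(b)\le J^3 .
\end{equation}

Let $\q'$ be the law under which all the $Z_p$ are independent and uniform on the circle. Let $j\le2J^7$ and expand $Y_b^j$. We have $\sum|b_p|\le\ee^{2B}$, and the integers that occur are at most $\ee^{jB}$. So \eqref{mv} gives
$$\big|\e[Y_b^j]-\q'[Y_b^j]\big|\le2\ee^{3jB}/T\le T^{-1/2}.$$
Since $\sum|b_p|^2\le2J^6n$, \eqref{hoef} gives $\q'[Y_b^{2J^7}]/(2J^7)!\le\ee^{-J^7}$. By Taylor's formula at order $2J^7$, we deduce that $|\e[\ee^{iY_b}]-\q'[\ee^{iY_b}]|\le2\ee^{-J^7}+4T^{-1/2}$.

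Finally, the expectation of $\exp(i\re b_pZ_p)$ is $1-|b_p|^2/4+O(|b_p|^4)$ for both the uniform and the Gaussian law. Hence
$$\big|\q'[\ee^{iY_b}]-\q[\ee^{iY_b}]\big|\le C\sum_{\log p>J^4}|b_p|^4\le CJ^{12}\ee^{-J^4}.$$
This proves \eqref{cf}, since $T^{-1/2}\le\ee^{-J^4}$. $\Box$

\pf{Proposition \ref{P:line}} We apply Lemma \ref{L:low} with $\eta=(L-\ell)/2$, noting that $H\subset[-L+\eta,L-\eta]$. Under $\p$, the terms $j=1$ of $S(h)$ add up to $U(h)+W_m(h)$. The terms $j\ge3$ contribute $O(1)$, and those with $j=2$ and $\log p\le J^4$ contribute $O(\log J)$. By \eqref{mv}, the sum of the terms with $j=2$ and $\log p>J^4$ has second moment $O(\ee^{-J^4})$. So this sum is at most $1$ in absolute value at all points of $H$, outside an event of probability $O(\ee^{n-J^4})$.

Recall that $2v_m=n+O(\log J)$ and $\log J=O(\log n+\log y)$. If $c_1$ is large, it follows that outside an event of probability at most $\ee^{-J}$, the inequality $\M_T\le n-y$ implies
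$$U(h)+X_m(h)\le-y+C\log J\le-0.9\,y\qquad\mbox{for all } h\in H .$$
In that case each $h\in H$ satisfies $U(h)\le-0.5\,y$ or $X_m(h)\le-0.4\,y$. By \eqref{g}, $\psi(h)G(h)\le\ee^{-2\lambda}\le\ee^{-2n}$. Then $\sum_jN_j\le\ee^{-n}$, and so $\Phi\ge1-\sum_jN_j\ge\frac12$.

As $\Phi$ is always positive, we obtain $\p(\M_T\le n-y)\le2\,\e[\Phi]+\ee^{-J}$. Lemmas \ref{L:tr} and \ref{L:dec} complete the proof of the Proposition, and hence of Theorem \ref{T:main}. $\Box$

\end{document}
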